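\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}
\usepackage{times}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\tsp}{\mathrm{tsp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title{The Euclidean universal TSP ratio is linear in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for every $d$, a linear order on $\real^d$ such that visiting any $n$ points in this order costs at most $Cd\log^6 n$ times the length of the shortest path through them, where $C$ is an absolute constant. Every order loses a factor $\min\{n-1,d\}$, by a theorem of Erschler and Mitrofanov. So the competitive ratio of the universal traveling salesman problem in $\real^d$ is $\min\{n,d\}$ up to a power of $\log n$. For $N$-point metrics of negative type, including all subsets of $\ell_1$, we obtain the ratio $C\log N\log^9 n$. The orders come from trees of random hyperplanes. The proof counts only those cells of the tree that contain two distant points of the input, and shows that there are few of them even when the input is chosen after the tree.
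\end{abstract}

\maketitle

\section{Introduction.}

A machine has $d$ dials, and every job needs its own setting of them. Each day a new batch of jobs arrives, and we would like to run them in a sequence that keeps the total adjustment small. This is a traveling salesman problem in $\real^d$. A cheap way to handle it is to rank all possible settings once, and to sort each batch by rank. When $d=2$, a space-filling curve gives a good ranking. How much do we lose when $d$ is large?

This is the \textbf{universal traveling salesman problem}. Let $(\mathcal M,\dist)$ be a metric space with a linear order $\le$. For $S=\{s_1<\dots<s_n\}\subset\mathcal M$ put
$$\cost_\le(S):=\sum_{i=1}^{n-1}\dist(s_i,s_{i+1}),$$
and let $\tsp(S)$ be the minimum of this sum over all enumerations of $S$. We call the pairs $\{s_i,s_{i+1}\}$ the \textbf{steps} of $S$. The \textbf{order ratio function} is
$$\rho_n(\mathcal M,\le):=\sup_{2\le |S|\le n}\frac{\cost_\le(S)}{\tsp(S)}.$$
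No step is longer than $\tsp(S)$, so $\rho_n\le n-1$ always.\footnote{We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. In particular, $C$ never depends on $d$. Logarithms are natural, and $\|\cdot\|$ is the Euclidean norm.}

Platzman and Bartholdi \cite{PB} found an order on the unit square with $\rho_n\lesssim\log n$. Bertsimas and Grigni \cite{BG} showed that this analysis is tight and conjectured that no order does better. Lower bounds for arbitrary orders on the square were proved by Hajiaghayi, Kleinberg and Leighton \cite{HKL} and by Kravaris \cite{Kra}, who obtained $\sqrt{\log n/\log\log n}$ and noted that his bound does not improve on $[0,1]^d$.

The dimension does have a price. Erschler and Mitrofanov \cite{EM} deduced from the Borsuk--Ulam theorem that every order on $[0,1]^d$ satisfies
\begin{equation}\label{eq:lower}
\rho_n([0,1]^d,\le)\ge\min\{n-1,d\}
\end{equation}
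(see subsection \ref{rem:lower}). The known orders pay much more. The Hilbert curve has a ratio that stays linear in $n$ until $n=2^d$ (subsection \ref{rem:curves}). To our knowledge, all earlier upper bounds are at least quadratic in $d$, up to logarithmic factors.

Our main result is that \eqref{eq:lower} is sharp up to a power of $\log n$.

\begin{theorem}\label{thm:main}
For every $d$ there is a linear order $\le$ on Euclidean space $\real^d$ such that
$$\rho_n(\real^d,\le)\lesssim d\log^6 n\qquad\text{for all }n\ge2.$$
\end{theorem}

Some remarks. First, one order serves all $n$. By the gap theorem for doubling spaces in \cite{EM}, it also satisfies $\rho_n\le C_d\log n$ for some $C_d$. Second, by John's theorem, every $d$-dimensional normed space now has an order with $\rho_n\lesssim d^{3/2}\log^6n$. Third, we make no claim that the exponent $6$ is optimal, and the theorem says nothing new about the conjecture of \cite{BG}.

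\subsection{Related literature on the universal TSP}

Jia, Lin, Noubir, Rajaraman and Sundaram \cite{JLNRS} built universal tours from \emph{sparse partitions}. These are partitions into cells of diameter at most $\Delta$ such that each ball of radius $\Delta/\sigma$ meets at most $\tau$ cells. The resulting ratio is at least of order $\sigma\tau$, and in $\real^d$ this product is at least $d^2$ up to logarithmic factors \cite{Fil}. Filtser \cite{Fil} used this method to get the ratio $\widetilde O(d^3)\log N$ for $N$-point spaces of doubling dimension $d$. Erschler and Mitrofanov \cite{EM} proved $\rho_n=O(\log n)$ for all spaces of finite Assouad--Nagata dimension, with a constant that depends on the space. For arbitrary $N$-point metrics, Gupta, Hajiaghayi and R\"acke \cite{GHR} obtained $O(\log^2N)$. On Ramanujan graphs, sets of $O(\log N)$ points force the ratio $\Omega(\log N)$ \cite{GKSS,BCK}, even for random orders \cite{BCK}.

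\subsection{A variant for finite spaces}

One can also measure the ambient space by its cardinality $N$. In this setting our method reaches beyond Euclidean metrics. A metric $\dist$ has \textbf{negative type} if $\sqrt{\dist}$ embeds isometrically in Hilbert space. All subsets of $L_p$ with $1\le p\le2$ have negative type.

\begin{theorem}\label{thm:finite}
Let $\mathcal M$ be an $N$-point metric space of negative type.
\begin{enumerate}
\item There is a linear order with $\rho_n(\mathcal M,\le)\lesssim\log N\,\log^9n$ for all $n\ge2$.
\item There is a random linear order such that every fixed $S\subset\mathcal M$ with $|S|=n\ge2$ has $\e\,\cost_\le(S)\lesssim(\log^{10}n)\,\tsp(S)$.
\end{enumerate}
\end{theorem}

For inputs of size polylogarithmic in $N$, part (1) improves $\log^2N$ to $\log N$ times a power of $\log\log N$. This is optimal up to that power (subsection \ref{rem:lower}). Part (2) does not depend on the ambient space at all, which is impossible for general metrics by \cite{BCK}.

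\subsection{Discussion of the proof and the new insight}

Cut space by a random hyperplane, put one side before the other, and continue independently on the two sides. Such trees are well known as random projection trees \cite{DF} and as STIT tessellations \cite{NW}. Our contribution is their analysis against an adversary who sees the tree.

The usual analysis of a hierarchical order charges every cell that meets $S$ its full diameter. That is the right accounting for Steiner trees, but it is wasteful for tours. A cell in $\real^d$ needs about $d$ cuts to shrink, whereas two points at a distance comparable to its diameter are separated after $O(1)$ cuts. So a typical cell is far larger than its intersection with $S$, and it is the intersection that determines the length of the steps.

The adversary can resist in two ways. He can place two distant parts of $S$ so that many cuts fail to separate them. He can also place a short part of $S$ on many cuts, so that it enters many cells. We prove one inequality that charges both to the same budget, which is about $d$ for each short piece of the optimal path.

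The \textbf{main difficulty} is that one lucky cut can serve many pieces at once, for instance when they lie in a common plane. We therefore sort the cells by the number $D$ of disjoint distant pairs of pieces that they contain. We then apply the inequality to a sample of the pieces of density about $1/D$, in the spirit of Clarkson and Shor \cite{CS}. This shows that such cells are $D$ times rarer, which compensates for their being $D$ times more expensive.

\section{Overview of the proof}

Let $\Omega:=\{x\in\real^q:\sum_i|x_i|\le1\}$. Nothing in Sections 2--4 depends on $q$. A \textbf{random cut} is the function $f(x)=\ip gx-\theta$, where $g$ is uniform in $\{-1,1\}^q$ and $\theta$ is independent and uniform in $[-1,1]$. By Khintchine's inequality, for $x,y\in\Omega$,
\begin{equation}\label{eq:sep}
\p\big(f(x)f(y)<0\big)=\tfrac12\,\e|\ip g{x-y}|\ge\tfrac14\|x-y\|.
\end{equation}
The \textbf{width} of a finite set $Y$ is $W(Y):=\frac12\e\max_{x,y\in Y}\ip g{x-y}$.

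A \textbf{random forest} of height $t$ consists of complete binary trees, with roots at level $0$ and leaves at level $t$. Every node $v$ that is not a leaf has children $v-$ and $v+$, and carries an independent random cut $f_v=\ip{g_v}\cdot-\theta_v$.

Fix \textbf{tolerances} $\varepsilon_0,\dots,\varepsilon_{t-1}\ge0$. A \textbf{routing} of a set $S$ assigns to each $x\in S$ a path from a root to a leaf, such that
$$s f_v(x)\ge-\varepsilon_j\quad\text{whenever the path goes from a node $v$ at level $j$ to its child $vs$.}$$
We say that $x$ \textbf{visits} the nodes of its path, and that a set visits a node if one of its points does. An order on $S$ is \textbf{compatible} with the routing if the points that visit any given node form an interval.

\begin{definition}
Fix a finite set $\mathcal Z\subset\Omega$ and a nonempty finite set $\mathcal U$ of unit vectors. A finite set $P$ is \textbf{$\eta$-thin} with \textbf{center} $z_P\in\mathcal Z$ if for every finite list of vectors $g_1,g_2,\dots$ there is $u\in\mathcal U$ such that
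$$\sum_a\max_{x\in P}\ip{g_a}{x-z_P}^2\le\eta^2\sum_a\ip{g_a}u^2.$$
\end{definition}

Short pieces of a path will turn out to be thin. Both theorems follow from the next statement, which deals with one scale $r$.

\begin{proposition}[There are few long steps]\label{prop:main}
Let $0<r\le2$, let $t\ge1$ and $k\ge\lambda\ge2$ be integers, and put $\eta:=10^{-7}r/\lambda^2$. Let $Y\subset\Omega$ be finite, and assume that
\begin{equation}\label{eq:hyp}
|\mathcal Z|,|\mathcal U|\le e^k,\qquad t\,(r+W(Y))\le e^\lambda,\qquad\sum_j\varepsilon_j\le\frac1{400}.
\end{equation}
With probability at least $1-e^{-k}$, a random forest of height $t$ with at most $k$ trees has the following property.

Take any $S\subset Y$ with $|S|\le e^\lambda$, any partition of $S$ into $m$ pieces that are $\eta$-thin, any routing of $S$, and any compatible order. Call a step \textbf{long} if its two points end at different leaves and the centers of their pieces are at distance at least $r$. \textbf{Then} there are at most $4000\,k\lambda^2m$ long steps.
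\end{proposition}

Sections \ref{sec:pattern} and \ref{sec:count} prove the proposition. Section \ref{sec:finite} deduces Theorem \ref{thm:finite} by a union bound. In $\real^d$ there are too many scales and locations for a union bound, so Section \ref{sec:construct} uses rounding and the local lemma instead. The tolerances are there to absorb the rounding errors. Section \ref{sec:ratio} completes the proof of Theorem \ref{thm:main}.

In the next two sections the data of Proposition \ref{prop:main} are fixed. Put
$$w:=\lceil1000\lambda/r\rceil,\qquad h:=3\lambda w,\qquad\mathcal D:=\big(w\z\cap[0,t]\big)\cup\{t\}.$$
Then $h\le6000\lambda^2/r$, and hence
\begin{equation}\label{eq:param}
200\,\eta h\le\tfrac14,\qquad|\mathcal D|\le tr+2\le e^{2\lambda}.
\end{equation}

\section{A few thin sets cannot realize a large pattern}\label{sec:pattern}

\begin{definition}
A \textbf{pattern} on $\mu$ indices is a family of disjoint connected sets of nodes of the forest, called \textbf{components}. Each component has a \textbf{label} $(i,i',j)\in[\mu]^2\times\mathcal D$, where $i=i'$ is allowed. We require the following.
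\begin{enumerate}
\item A component with label $(i,i',j)$ lies in the levels $\le j$. Its nodes at level $j$ are its \textbf{ends}. Each of its other nodes is called \textbf{inner} and has one or two children in the component.
\item The top node of a component is a root, or a child of a node of another component.
\end{enumerate}
Routed sets $P_1,\dots,P_\mu$ \textbf{realize} the pattern if $P_i$ and $P_{i'}$ both visit every node of every component with a label $(i,i',j)$.
\end{definition}

Given centers $z_1,\dots,z_\mu$, we write $\delta(v):=\|z_i-z_{i'}\|$ for a node $v$ in such a component.

\begin{lemma}[The budget inequality]\label{lem:budget}
With probability at least $1-e^{-k}$ the following holds. Let $1\le\mu\le e^\lambda$, and let $P_1,\dots,P_\mu\subset Y$ be $\eta$-thin. Suppose that, under some routing, they realize a pattern with $\ell$ components, $E$ ends and $T$ nodes. Then
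\begin{equation}\label{eq:budget}
\frac14\sum_{v\ \mathrm{inner}}\delta(v)+\frac E2\le5k\mu+8\lambda\ell+200\,\eta T.
\end{equation}
\end{lemma}

\begin{proof}
We give each pattern a random weight. The total weight will have small expectation, while a realized pattern that violates \eqref{eq:budget} will have large weight.

\textbf{The weights.} Fix $\mu$ and a list $(z_i,u_i)_{i\le\mu}$ in $\mathcal Z\times\mathcal U$. Put $\eta_j:=\eta+\varepsilon_j$. For a node $v$ at level $j<t$, define
$$\xi_{v,i}:=\exp\left(\frac18\Big(1+\ip{g_v}{u_i}^2-\frac{|f_v(z_i)|}{\eta_j}\Big)\right),\qquad
\omega_{v,i}(s):=\begin{cases}1&\text{if }sf_v(z_i)\ge0,\\ \xi_{v,i}&\text{otherwise.}\end{cases}$$
Integrating first over $\theta_v$, and then using $\e\exp(\ip gu^2/4)\le\sqrt2$ for unit vectors $u$, we get
\begin{equation}\label{eq:moments}
\e\,\xi_{v,i},\ \e\,\xi_{v,i}^2\le8\eta_j\cdot e^{1/4}\sqrt2\le15\eta_j.
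\end{equation}
Say that $v$ \textbf{splits} $Y$ if $\min_Yf_v\le\varepsilon_j$ and $\max_Yf_v\ge-\varepsilon_j$. This has probability $p_j\le W(Y)+\varepsilon_j$. By \eqref{eq:hyp}, $\sum_jp_j\le2e^\lambda$.

The weight of a pattern is the product of the following factors.
\begin{itemize}
\item Each component contributes $e^{-7\lambda}$.
\item Let $v$ be an inner node at level $j$, in a component with indices $i,i'$. Let $\Sigma\subset\{-,+\}$ be the set of signs of its children in that component. Then $v$ contributes
$$e^{\delta(v)/4-200\eta_j}\,e^{|\Sigma|-1}\prod_{s\in\Sigma}A_s,\qquad\text{where }A_s:=\omega_{v,i}(s)\,\omega_{v,i'}(s).$$
\item An inner node with a child in another component also contributes the indicator that it splits $Y$.
\end{itemize}

\textbf{The expected total weight is at most $e^k$.} There are at most $e^{4\lambda}$ labels. Put $\beta:=2e^{-3\lambda}$ and
$$F_j:=(1+\beta)^2\exp\Big(\beta\sum_{j\le j'<t}p_{j'}\Big)\le\exp(4\beta e^\lambda)\le2.$$
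Fix a node $v$ at level $j$ and the label of its component. Consider all ways of completing the pattern below $v$. For each of them, take the product of the factors of $v$, of the nodes below $v$, and of the components that start strictly below $v$. We claim that the sum of these products has expectation at most $F_j$.

We use downward induction on $j$. For $j=t$ the sum is $1$. For $j<t$, the induction hypothesis shows that a child of $v$ which starts a new component contributes at most $e^{4\lambda}e^{-7\lambda}F_{j+1}\le\beta$ in expectation. So if $v$ is an end, the expectation is at most $(1+\beta)^2\le F_j$.

Suppose that $v$ is inner. Write $\delta=\delta(v)$, $\xi=\xi_{v,i}$ and $\xi'=\xi_{v,i'}$. Almost surely,
$$A_+A_-=\xi\xi',\qquad A_++A_-\le\mathbf 1\{f_v(z_i)f_v(z_{i'})>0\}+\xi+\xi'+\xi\xi'.$$
By \eqref{eq:sep}, \eqref{eq:moments} and the Cauchy--Schwarz inequality,
$$\e A_+A_-\le15\eta_j,\qquad\e\big[(A_++A_-)(1+\beta\mathbf 1\{v\text{ splits }Y\})\big]\le1-\frac\delta4+\beta p_j+90\eta_j.$$
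The cut at $v$ and the two subtrees below $v$ are independent. Summing over $\Sigma$, the expectation is therefore at most
$$e^{\delta/4-200\eta_j}\Big[F_{j+1}\Big(1-\frac\delta4+\beta p_j+90\eta_j\Big)+15e\,\eta_jF_{j+1}^2\Big]\le F_{j+1}e^{\beta p_j}=F_j.$$
Here we used $F_{j+1}\le2$, $90+30e<200$ and $1+x\le e^x$. This proves the claim. Each root is either unused or the top of a component, so the expected total weight of all patterns is at most $(1+\beta)^k\le e^k$.

There are at most $e^{2k\mu}$ lists of length $\mu$. By Markov's inequality, outside an event of probability $\sum_{\mu\ge1}e^{2k\mu+k-5k\mu}\le e^{-k}$, every pattern has weight at most $e^{5k\mu}$, for every $\mu\le e^\lambda$ and every list. Assume that this holds.

\textbf{Realized patterns are heavy.} Take a pattern realized by $P_1,\dots,P_\mu$. Let $z_i$ be the center of $P_i$, and put $a_{v,i}:=\max_{x\in P_i}|\ip{g_v}{x-z_i}|$.

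Suppose that a factor $\xi_{v,i}$ occurs in the weight, with $v$ at level $j$. Then for some sign $s$ we have $sf_v(z_i)<0$, while $sf_v(x)\ge-\varepsilon_j$ for some $x\in P_i$. Hence
$$\frac{|f_v(z_i)|}{\eta_j}\le\frac{a_{v,i}+\varepsilon_j}{\eta+\varepsilon_j}\le1+\frac{a_{v,i}^2}{\eta^2}.$$
For each $i$, list the vectors $g_v$ of all these occurrences, with multiplicity. Let $u_i$ be the vector given by the thinness of $P_i$ for this list. With this choice, the product of all the factors $\xi_{v,i}$ is at least $1$.

If an inner node has a child in another component, then points of $Y$ visit both of its children, so it splits $Y$. Exactly $E-\ell$ inner nodes have $|\Sigma|=2$. Every inner node lies above an end of its component, so the tolerances of the inner nodes sum to at most $E/400$. Taking the logarithm of the weight gives
$$5k\mu\ge\frac14\sum_{v\ \mathrm{inner}}\delta(v)-200\,\eta T-\frac E2+(E-\ell)-7\lambda\ell,$$
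which implies \eqref{eq:budget}.
\end{proof}

\section{Counting the long steps}\label{sec:count}

We now deduce Proposition \ref{prop:main} from the conclusion of Lemma \ref{lem:budget}. Fix $S$, its $m$ pieces, the routing and the order.

Call two pieces \textbf{distant} if their centers are at least $r$ apart. For a node $v$, let $\nu(v)$ be the largest number of disjoint distant pairs among the pieces that visit $v$. It can only decrease as we go down the tree. If $\nu(v)\ge1$, the \textbf{type} of $v$ is the power of two $D$ with $D\le\nu(v)<2D$. Since $D\le m/2$, there are at most $2\lambda$ types.

A \textbf{checkpoint} is a node whose level is a multiple of $w$. A \textbf{seed} is a checkpoint $v$ with $\nu(v)\ge1$ which is a root, or has a descendant of the same type $w$ levels below it.

\begin{lemma}\label{lem:near}
Every node $u$ with $\nu(u)\ge1$ is a seed or lies fewer than $h$ levels below a seed.
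\end{lemma}

\begin{proof}
Let $v_0,v_1,\dots$ be the checkpoints on the path from $u$ up to its root. Their types do not decrease. So either one of $v_0,\dots,v_{2\lambda}$ is a root, or two consecutive ones among them have the same type. In both cases one of them is a seed. It lies fewer than $(2\lambda+1)w\le h$ levels above $u$.
\end{proof}

\begin{lemma}[Seeds of large type are rare]\label{lem:seeds}
There are at most $km/D$ seeds of type $D$. These seeds and their ancestors form a set of $T_D\le k+500k\lambda m/(Dr)$ nodes.
\end{lemma}

\begin{proof}
There are at most $k\le km/(2D)$ roots. It remains to treat the seeds $v_1,\dots,v_\ell$ of type $D$ that are not roots, and we may assume $\ell\ge1$.

For a checkpoint $v$ of type $D$ and any piece $P$, let $H(v,P)$ be the set of pieces that visit $v$ and have their center at distance at least $r/2$ from $z_P$. It contains a member of each distant pair that visits $v$, so $|H(v,P)|\ge D$. There are at most $|S|\,|\mathcal D|\,m\le e^{4\lambda}$ such sets. If we draw $\lceil4\lambda m/D\rceil$ pieces independently and uniformly, then each set is missed with probability less than $e^{-4\lambda}$. So some family $\mathcal P$ of $\mu\le5\lambda m/D$ pieces meets all of them.

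Every checkpoint $v$ of type $D$ is then visited by two pieces of $\mathcal P$ whose centers are at least $r/2$ apart. Indeed, take any $P$, then $P'\in\mathcal P\cap H(v,P)$, and then $P''\in\mathcal P\cap H(v,P')$.

List $v_1,\dots,v_\ell$ by nondecreasing level. Let $v_a'$ be a descendant of $v_a$ of type $D$ that lies $w$ levels below it. Let $C_a$ be the path from the root to $v_a'$, with the nodes of $C_1,\dots,C_{a-1}$ removed. No earlier path contains a proper descendant of $v_a$, so $C_a$ is a path with at least $w$ nodes. Label it by the two pieces of $\mathcal P$ found for $v_a'$ and by the level of $v_a'$.

This is a pattern realized by $\mathcal P$. It has $T\ge w\ell$ nodes, and at least half of them are inner. By \eqref{eq:budget},
$$\frac{rT}{16}\le5k\mu+\frac{8\lambda T}w+200\,\eta T\le5k\mu+\frac{rT}{100}.$$
Thus $T\le100k\mu/r\le500k\lambda m/(Dr)$, and $\ell\le T/w\le km/(2D)$.
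\end{proof}

For a seed $v$ of type $D$, fix $\nu(v)$ disjoint distant pairs that visit $v$, and let $K_v$ be the set of their members. Then $|K_v|<4D$. By maximality, every distant pair that visits $v$ has a member in $K_v$. If $v$ is at level $j$ and $P\in K_v$, let $N(v,P)$ be the number of descendants of $v$ at level $\min\{j+h,t\}$ that $P$ visits.

\begin{lemma}[Pieces do not break up much below the seeds]\label{lem:frag}
For every $D$,
$$\sum_{v\text{ seed of type }D}\ \sum_{P\in K_v}N(v,P)\le900\,k\lambda m.$$
\end{lemma}

\begin{proof}
Sort the seeds of type $D$ into $3\lambda$ classes according to their level modulo $h$. Fix a class $V$.

Let $\mathcal P$ contain each piece independently with probability $1/(4D)$. Call $v\in V$ \textbf{chosen} if $K_v\cap\mathcal P$ consists of exactly one piece, and denote this piece by $P_v$. For each $P\in K_v$, the probability that $v$ is chosen and $P_v=P$ is at least $1/(4eD)$. Put $E:=\sum_{v\text{ chosen}}N(v,P_v)$.

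For a chosen $v$, let $U_v$ be the union of the paths from the root to the nodes counted by $N(v,P_v)$. Go through the chosen seeds by nondecreasing level, and remove from each $U_v$ the nodes of the earlier sets. Two levels in $V$ are equal or differ by at least $h$, so we remove only an initial segment of the path from the root to $v$. What remains of $U_v$ has one or two components. Label them by $P_v$, taken twice, and by the last level of $U_v$.

We obtain a pattern realized by $\mathcal P$. It has $E$ ends, at most $2|V|$ components, and at most $T_D+hE$ nodes. By \eqref{eq:budget}, \eqref{eq:param} and Lemma \ref{lem:seeds},
$$E\le20k|\mathcal P|+64\lambda|V|+800\,\eta T_D\le20k|\mathcal P|+64\lambda|V|+\frac{km}D.$$
This also holds when no seed is chosen. Taking expectations over $\mathcal P$ gives
$$\frac1{4eD}\sum_{v\in V}\sum_{P\in K_v}N(v,P)\le\frac{6km}D+64\lambda|V|.$$
By Lemma \ref{lem:seeds}, the right-hand sides sum to at most $82k\lambda m/D$ over the $3\lambda$ classes. Finally, $4e\cdot82<900$.
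\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By compatibility, fewer than $k$ steps join points with different roots. Consider any other long step $\{x,y\}$, and let $u$ be the last node that both points visit. Then $u$ is not a leaf and $\nu(u)\ge1$. Let $v$ be the seed given by Lemma \ref{lem:near}, and let $j$ be its level.

The pieces of $x$ and $y$ form a distant pair that visits $v$. So one of them, say the piece $P$ of $x$, lies in $K_v$. Let $v'$ be the node that $x$ visits at level $\min\{j+h,t\}$. This level is larger than that of $u$, so $y$ does not visit $v'$. Charge the step to the triple $(v,P,v')$.

The points that visit $v'$ form an interval, and at most two steps have exactly one point in an interval. So each triple is charged at most twice. By Lemma \ref{lem:frag} there are at most $2\lambda\cdot900k\lambda m$ triples. Hence there are at most $k+3600k\lambda^2m\le4000k\lambda^2m$ long steps.
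\end{proof}

\section{Analyzing finite spaces of negative type}\label{sec:finite}

We prove Theorem \ref{thm:finite}. After rescaling, we may assume that $\mathcal M\subset\Omega$ and $\dist(x,y)=\|x-y\|^2$. Take one infinite binary tree of independent random cuts. Route each point by the signs of the cuts, with zero tolerances, and order the routes lexicographically. Almost surely this is a linear order on $\mathcal M$. We show that it satisfies (1) with probability at least $1-1/N$.

Put $k:=\lceil100\log N\rceil$ and $\mathcal Z:=\mathcal M$. Let $\mathcal U$ be the set of normalized differences of distinct points of $\mathcal M$. Consider all triples $(r,Y,\lambda)$ of the following form. The number $r$ is a power of two such that $\|x-y\|\in[2r,4r)$ for some $x,y\in\mathcal M$. The set $Y$ is a ball of $\mathcal M$. The integer $\lambda\in[2,k]$ satisfies \eqref{eq:hyp} with $t=t_r:=\lceil2k/r\rceil$.

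There are at most $N^4k$ triples. By \eqref{eq:sep}, two points with $\|x-y\|\in[2r,4r)$ visit the same node at level $t_r$ with probability at most $e^{-k}$. So with probability at least $1-(N^4k+N^2)e^{-k}\ge1-1/N$, this happens for no pair, and the conclusion of Proposition \ref{prop:main} holds for all triples. Assume this.

Let $S\subset\mathcal M$, $n=|S|$ and $L=\tsp(S)$. We may assume $n>k$, since otherwise the trivial bound $n-1$ suffices. The steps of $\dist$-length less than $L/n$ cost at most $L$ in total. Each of the other steps has $\|x-y\|\in[2r,4r)$ for one of $O(\log n)$ powers of two $r$, and these satisfy $L/(16n)<r^2\le L$. Fix such an $r$.

Let $Y$ be the ball of $\dist$-radius $L$ around a point of $S$. It contains $S$. The standard bound on the maximum of subgaussian variables gives $W(Y)\le\sqrt{2L\log N}\le4r\sqrt{kn}$. Hence
$$t_r(r+W(Y))\le3k(1+4\sqrt{kn})\le n^3,$$
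and we may take $\lambda:=\lceil3\log n\rceil$.

Cut an optimal path through $S$ into $m\le1+L\lambda^2/\eta^2$ subpaths of $\dist$-length at most $\eta^2/\lambda^2$. We claim that each subpath $x_0,\dots,x_p$ is $\eta$-thin with center $x_0$. The argument is that of the Rademacher--Menshov inequality.

Call the vectors $x_{(a+1)2^i}-x_{a2^i}$ with $(a+1)2^i\le p$ \textbf{links}. At most $\lambda$ values of $i$ occur. For each $i$, the triangle inequality for $\dist$ shows that the squared norms of the links sum to at most $\eta^2/\lambda^2$. Every $x_a-x_0$ is a sum of at most $\lambda$ distinct links. So for any list $(g_c)$,
$$\sum_c\max_a\ip{g_c}{x_a-x_0}^2\le\lambda\sum_{\text{links }y}\ \sum_c\ip{g_c}y^2\le\eta^2\max_{u\in\mathcal U}\sum_c\ip{g_c}u^2,$$
as claimed.

Each point is within Euclidean distance $\eta\le r/2$ of the center of its piece. So all steps with $\|x-y\|\in[2r,4r)$ are long. By Proposition \ref{prop:main}, they cost at most
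$$16r^2\cdot4000k\lambda^2m\lesssim k\lambda^8L.$$
Summing over $r$ proves (1).

For (2), apply what we have just proved to $S\subset\Omega$ in place of $\mathcal M$. The order induced on $S$ has ratio $\lesssim\log^{10}n$ with probability at least $1-1/n$, and it always has ratio at most $n$. \qed

\section{Constructing an order on Euclidean space}\label{sec:construct}

We turn to Theorem \ref{thm:main}, and we may assume $d\ge2$. The linear orders on $\real^d$ form a compact subset of $\{0,1\}^{\real^d\times\real^d}$, and a bound on the cost of a given finite set is a closed condition. So it suffices to find a good order on each finite set $X\subset\real^d$.

Let $C_0$ be a large absolute integer, and put
$$R:=C_0d^2,\qquad M:=R^3,\qquad t_b:=M^b.$$
Take $q=d$, and rescale so that $X\subset\frac12\Omega$ and $\operatorname{diam}X\le1/(RM)$. Choose $B$ so large that all nonzero distances in $X$ exceed $1/t_{B-2}$.

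\subsection*{Rounding}
We round the points before cutting them, so that the cuts near the top of the tree cannot break a small ball into many parts. The construction uses the familiar $d+1$ shifted grids, composed from fine to coarse as in \cite{JLNRS}.

\begin{lemma}\label{lem:round}
There are maps $\pi_b:\real^d\to(10/t_b)\z^d$, for $1\le b\le B+2$, such that:
\begin{enumerate}
\item $\|\pi_b(x)-x\|\le6d^{3/2}/t_b$;
\item $\pi_b(x)$ determines $\pi_{b'}(x)$ for all $b'\le b$;
\item $\pi_b$ takes at most $d+1$ values on any ball of radius $1/t_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=10/t_b$, and let $G_j:=s\big((j,\dots,j)+(d+1)\z^d\big)$ for $0\le j\le d$. A real number is at distance more than $sd/2$ from $s(j+(d+1)\z)$ for at most one $j$. So every $x\in\real^d$ is within $\ell_\infty$-distance $sd/2$ of a point of some $G_j$. Let $\sigma_b(x)$ be this point, for the least such $j$. Then $\|\sigma_b(x)-x\|\le5d^{3/2}/t_b$. Two points that are sent to different elements of the same $G_j$ are at least $s$ apart. Hence $\sigma_b$ takes at most $d+1$ values on a set of diameter less than $s$.

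Define $\pi_b:=\sigma_b\circ\sigma_{b+1}\circ\dots\circ\sigma_{B+2}$. Then (2) is clear, and (1) follows by summing a geometric series. The maps applied before $\sigma_b$ send a ball of radius $1/t_b$ to a set of diameter less than $10/t_b$, which gives (3).
\end{proof}

Take a binary tree of independent random cuts, with its root at depth $t_0=1$ and its leaves at depth $t_{B+1}$. For $0\le b\le B$, \textbf{block $b$} consists of the depths in $[t_b,t_{b+1})$. At a node $v$ in block $b$, send $x\in X$ to the child given by the sign of $f_v(\pi_{b+2}(x))$. All these rounded points lie in $\Omega$, and
\begin{equation}\label{eq:tol}
|f_v(\pi_{b+2}(x))-f_v(x)|\le6d^2/t_{b+2}.
\end{equation}
The \textbf{cell} of a node is the set of points of $X$ that visit it. Let $\mathcal F_b$ be the $\sigma$-field generated by the cuts at depths less than $t_b$.

\subsection*{The bad events}
Put $p:=M^{-200d}$. We define two kinds of bad events. Each bad event $\mathcal E$ will have a \textbf{start} $a$ and a \textbf{finish} $a'\le a+3$ such that
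\begin{equation}\label{eq:start}
\p(\mathcal E\mid\mathcal F_a)\le p\ \text{ always},\qquad\mathcal E\in\mathcal F_{a'}.
\end{equation}

\textbf{KIND A: a cell is too large.} Let $0\le b\le B$, and let $x,y\in X$ satisfy $R/t_{b+1}<\|x-y\|\le R/t_b$. The bad event is that $x$ and $y$ visit the same node at depth $t_{b+1}$. It has start $b$ and finish $b+1$. It depends on $x,y$ only through the pair $(\pi_{b+2}(x),\pi_{b+2}(y))$, which we call its \textbf{address}. We keep one event for each address.

The two rounded points are at least $R/(2t_{b+1})$ apart, and block $b$ contains at least $t_{b+1}/2$ depths. By \eqref{eq:sep}, the conditional probability in \eqref{eq:start} is at most $e^{-R/16}$. This is at most $p$ when $C_0$ is large.

If no event of kind A with finish at most $b$ occurs, then by induction
\begin{equation}\label{eq:diam}
\text{every cell at depth $t_b$ has diameter at most $R/t_b$.}
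\end{equation}

\textbf{KIND B: a ball contains too many long steps.} Let $1\le b\le B-1$ and $x\in\pi_{b+1}(X)$. The point $x$ is the address of the event. Put $Y:=\{y\in X:\|y-x\|\le1/t_b\}$.

The route of $y$ down to depth $t_{b-1}$ is determined by $\pi_b(y)$ and the cuts. So by Lemma \ref{lem:round}, $Y$ visits at most $d+1$ nodes at depth $t_{b-1}$. Given $\mathcal F_{b-1}$, the subtrees from these nodes down to depth $t_{b+2}$ form a random forest of height $t=t_{b+2}-t_{b-1}$. By \eqref{eq:tol}, the routes of $Y$ form a routing in this forest, with tolerances that sum to at most $18d^2/M\le1/400$.

Consider each power of two $r$ with
\begin{equation}\label{eq:scale}
\frac1{Rt_{b+1}}<r\le\frac1{Rt_b},
\end{equation}
and each integer $\lambda\ge3\log M$. Put $k:=100d\lambda$ and $\eta:=10^{-7}r/\lambda^2$. Let $\mathcal Z$ be a maximal $\eta/4$-separated subset of $Y$, and let $\mathcal U$ be a $\frac12$-net of the unit sphere with at most $5^d$ elements. Then \eqref{eq:hyp} holds, because
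$$|\mathcal Z|\le(10^8RM\lambda^2)^d\le e^k,\qquad t(r+W(Y))\le M^2(1+\sqrt d)\le M^3\le e^\lambda.$$

The bad event is that the conclusion of Proposition \ref{prop:main} fails \emph{for the actual routes of $Y$}, for some such $r$ and $\lambda$. It has start $b-1$ and finish $b+2$. By the proposition, its conditional probability is at most $M\sum_{\lambda\ge3\log M}e^{-100d\lambda}\le p$.

\begin{lemma}\label{lem:lll}
The cuts can be chosen so that no bad event occurs.
\end{lemma}

\begin{proof}
We use the Lov\'asz local lemma \cite{EL} in the following form. Suppose that finitely many events are determined by independent variables, that each has probability at most $p'$, and that each shares a variable with at most $\Delta$ others. If $4p'(\Delta+1)\le1$, then with positive probability none of them occurs.

We fix the blocks one at a time. When the blocks before $b$ have been fixed, we require that
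\begin{equation}\label{eq:inv}
\p(\mathcal E\mid\mathcal F_b)\le p^{2^{a-b}}\quad\text{for every bad event with }a\le b\le a'.
\end{equation}
For $b=a$ this holds by \eqref{eq:start}. For $b=a'$ the left-hand side is $0$ or $1$, so \eqref{eq:inv} says that $\mathcal E$ does not occur. In particular, \eqref{eq:diam} holds when we come to choose block $b$.

Call a bad event \textbf{active} if $a\le b<a'$. For an active $\mathcal E$, let $\mathcal E^*$ be the event that $\p(\mathcal E\mid\mathcal F_{b+1})>p^{2^{a-b-1}}$. By Markov's inequality and \eqref{eq:inv}, it has probability at most $p^{2^{a-b-1}}\le p^{1/8}=M^{-25d}$.

Take one variable for each node at depth $t_b$, consisting of all the cuts of block $b$ in its subtree. An active event $\mathcal E$ is determined by the routes of some points of $X$ that lie within distance $1/t_{b-1}$ of each point of its address. So $\mathcal E^*$ depends only on the variables of the cells that contain these points. By \eqref{eq:diam}, two events that share a variable have addresses within distance $3/t_{b-1}$ of each other.

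The active events form four families, one of kind A and three of kind B. Each address consists of one or two points of $(10/t_{b+2})\z^d$, and a ball of radius $3/t_{b-1}$ contains at most $M^{3d}$ such points. Thus $\Delta\le4M^{6d}$. The local lemma gives a choice of block $b$ that avoids every $\mathcal E^*$, and then \eqref{eq:inv} holds for $b+1$.
\end{proof}

Fix such a choice of cuts. By \eqref{eq:diam}, distinct points of $X$ end at distinct leaves. We order $X$ lexicographically by routes.

\section{Analyzing the competitive ratio in Euclidean space}\label{sec:ratio}

Let $S\subset X$, $n=|S|$ and $L=\tsp(S)$. We may assume $n\ge d$, since otherwise the trivial bound suffices. Put
$$\lambda:=\lceil3\log M+\log n\rceil\lesssim\log n,\qquad k:=100d\lambda.$$
The steps shorter than $L/n$ cost at most $L$ in total. Each of the other steps has length in $[2r,4r)$ for one of $O(\log n)$ powers of two $r\le L$. Fix such an $r$, and let $J$ be the number of steps with length in $[2r,4r)$. Let $b$ satisfy \eqref{eq:scale}. By the scaling of $X$ and the choice of $B$, we have $1\le b\le B-1$.

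\textbf{Localizing.} Put $\eta:=10^{-7}r/\lambda^2$. Cut an optimal path through $S$ into $m\le1+4L/\eta$ subpaths of length at most $\eta/4$. These are our pieces. Take a randomly shifted grid of cubes of side $10\sqrt d\,r$, and assign each piece to the cube that contains its first point.

For each of the $J$ steps, the first points of its two pieces are at most $5r$ apart. So they lie in the same cube with probability at least $1/2$. Fix a shift for which this holds for at least $J/2$ of the steps.

Consider a cube with $m'\ge1$ pieces, and let $S'$ be their union. Then $\operatorname{diam}S'\le11dr\le1/(2t_b)$. If $y\in S'$, then $S'$ lies in the set $Y$ of the event of kind B with index $b$ and address $\pi_{b+1}(y)$. This event does not occur.

\textbf{The pieces are thin.} For a piece $P\subset S'$, choose $z_P\in\mathcal Z$ within distance $\eta/4$ of its first point. Then $P$ lies on a polygonal path that starts at $z_P$ and has edge vectors $y_1,y_2,\dots$ with $\sum_i\|y_i\|\le\eta/2$. For a matrix $G$ with rows $g_a$, Minkowski's inequality gives
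$$\Big(\sum_a\max_{x\in P}\ip{g_a}{x-z_P}^2\Big)^{1/2}\le\sum_i\|Gy_i\|\le\frac\eta2\|G\|_{\mathrm{op}}\le\eta\max_{u\in\mathcal U}\|Gu\|.$$
The last step uses that $\mathcal U$ is a $\frac12$-net. So $P$ is $\eta$-thin.

\textbf{The steps are long.} Take one of the $J$ steps that has both points in $S'$. It is also a step of $S'$. The centers of its pieces are at least $2r-\eta\ge r$ apart. By \eqref{eq:scale} we have $2r>R/t_{b+2}$, so by \eqref{eq:diam} its points visit different nodes at depth $t_{b+2}$. Hence the step is long, and $S'$ contains at most $4000k\lambda^2m'$ such steps.

Summing over the cubes gives $J\le8000k\lambda^2m$. So the steps at scale $r$ cost at most
$$4rJ\lesssim rk\lambda^2\Big(1+\frac{\lambda^2L}r\Big)\lesssim d\lambda^5L.$$
Summing over the $O(\log n)$ values of $r$ gives $\cost_\le(S)\lesssim(d\log^6n)\,\tsp(S)$. This proves Theorem \ref{thm:main}. \qed

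\section{Remarks}

\subsection{The factor $d$ is necessary}\label{rem:lower}
For completeness we derive the bound \eqref{eq:lower} of \cite{EM} from Ky Fan's lemma \cite{Fan}. The lemma concerns a centrally symmetric triangulation of the $(d-1)$-sphere whose vertices are labelled by nonzero integers. Suppose that antipodal vertices have opposite labels and that adjacent vertices never do. Then some simplex has $d$ vertices whose labels have distinct absolute values and, when sorted by absolute value, alternate in sign.

Take any order on $[-1,1]^d$, and triangulate the boundary of the cube symmetrically with vertices in $\frac1s\z^d$, for an integer $s\ge2$. Rank the antipodal pairs of vertices by their earlier element. Label the earlier element of the $j$-th pair by $j$ and the later one by $-j$. Let $\sigma$ be the simplex given by the lemma.

The earlier elements of the corresponding $d$ pairs form an increasing sequence $x_1<\dots<x_d$ that alternates between $\sigma$ and $-\sigma$. So does the sequence $x_1<\dots<x_d<-x_d$. Since $\operatorname{diam}\sigma\le\sqrt d/s$, taking initial segments and letting $s\to\infty$ gives \eqref{eq:lower}.

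Taking $s=d^2$ instead gives a Euclidean set of $N\le(2d^2+1)^d$ points on which every order has $\rho_{d+1}\gtrsim d$. So for inputs of size $O(\log N)$, no bound better than $\log N/\log\log N$ is possible in Theorem \ref{thm:finite}(1).

\subsection{Comparison with space-filling curves}\label{rem:curves}
Suppose that an order on $[0,1]^d$ visits the interiors of the $2^d$ subcubes of side $\frac12$ one after another, as the Hilbert and Lebesgue curves do. The points $(\frac12,\dots,\frac12,0)$ and $(\frac12,\dots,\frac12,\frac12)$ are common corners of $2^{d-1}$ subcubes. In each of $j$ of these subcubes, take an interior point very close to each of the two corners. The order makes at least $j$ steps of length about $\frac12$, while the optimal path has length about $\frac12$. Hence $\rho_n\ge\lfloor n/2\rfloor$ for all $2\le n\le2^d$. The cause is that many cells are cut by the same hyperplane. This is why our tree draws a new direction at every node.

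\subsection{What remains open}
Our method gains over the usual count of cells only when $S$ is small compared with the ambient space. In particular, Theorem \ref{thm:finite} does not improve the bound $O(\log^2N)$ of \cite{GHR} on the ratio over \emph{all} subsets of an $N$-point space. We also do not know the correct power of $\log n$ in Theorem \ref{thm:main}, or the correct power of $d$ for general norms. For $\ell_\infty^d$ and $n$ polynomial in $d$, the latter now lies between $1$ and $3/2$.

\begin{thebibliography}{JLNRS05}

\bibitem[BCK11]{BCK} A. Bhalgat, D. Chakrabarty and S. Khanna. Optimal lower bounds for universal and differentially private Steiner trees and TSPs. In \emph{APPROX-RANDOM}, 2011.

\bibitem[BG89]{BG} D. Bertsimas and M. Grigni. Worst-case examples for the spacefilling curve heuristic for the Euclidean traveling salesman problem. \emph{Oper. Res. Lett.} 8 (1989).

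\bibitem[CS89]{CS} K. Clarkson and P. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4 (1989).

\bibitem[DF08]{DF} S. Dasgupta and Y. Freund. Random projection trees and low dimensional manifolds. In \emph{STOC}, 2008.

\bibitem[EL75]{EL} P. Erd\H{o}s and L. Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, North-Holland, 1975.

\bibitem[EM23]{EM} A. Erschler and I. Mitrofanov. Assouad--Nagata dimension and gap for ordered metric spaces. \emph{Comment. Math. Helv.} 98 (2023). arXiv:2109.12181.

\bibitem[Fan52]{Fan} K. Fan. A generalization of Tucker's combinatorial lemma with topological applications. \emph{Ann. of Math.} 56 (1952).

\bibitem[Fil20]{Fil} A. Filtser. Scattering and sparse partitions, and their applications. In \emph{ICALP}, 2020.

\bibitem[GHR06]{GHR} A. Gupta, M. Hajiaghayi and H. R\"acke. Oblivious network design. In \emph{SODA}, 2006.

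\bibitem[GKSS10]{GKSS} I. Gorodezky, R. Kleinberg, D. Shmoys and G. Spencer. Improved lower bounds for the universal and a priori TSP. In \emph{APPROX-RANDOM}, 2010.

\bibitem[HKL06]{HKL} M. Hajiaghayi, R. Kleinberg and T. Leighton. Improved lower and upper bounds for universal TSP in planar metrics. In \emph{SODA}, 2006.

\bibitem[JLNRS05]{JLNRS} L. Jia, G. Lin, G. Noubir, R. Rajaraman and R. Sundaram. Universal approximations for TSP, Steiner tree, and set cover. In \emph{STOC}, 2005.

\bibitem[Kra24]{Kra} C. Kravaris. Lower bounds for the universal TSP on the plane. arXiv:2412.16448, 2024.

\bibitem[NW05]{NW} W. Nagel and V. Weiss. Crack STIT tessellations: characterization of stationary random tessellations stable with respect to iteration. \emph{Adv. in Appl. Probab.} 37 (2005).

\bibitem[PB89]{PB} L. Platzman and J. Bartholdi. Spacefilling curves and the planar travelling salesman problem. \emph{J. ACM} 36 (1989).

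\end{thebibliography}

\end{document}
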